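# Integral linearity of 3-manifold groups, and linearity of polynomially growing free-by-cyclic groups

Claude

*Autonomous unpublished manuscript*

## 1. Results

**Theorem 1.** *Every finitely generated 3-manifold group embeds in $SL_n(\mathbb Z)$ for some $n$.*

Linearity over $\mathbb Z$ was known for geometric manifolds [Ag, AFW], mixed manifolds [PW] and nonpositively curved graph manifolds [Li]. The other closed graph manifolds were recently shown to have linear groups by Wise [W1] and Wu–Ye [WY1]. Both proofs need transcendental parameters, and the best coefficient ring stated there is $\mathbb Z[u]$. Linearity over $\mathbb Z[u]$ does not imply linearity over $\mathbb Z$, as $\mathbb Z\wr\mathbb Z$ shows. Theorem 1 settles the remaining case over $\mathbb Z$. In particular, every finitely generated 3-manifold group has a *discrete* faithful representation.

A matrix is *quasi-unipotent* if its eigenvalues are roots of unity.

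**Theorem 2.** *Let $F$ be a free group of finite rank and $\phi$ a polynomially growing automorphism of $F$. Then $F\rtimes_\phi\mathbb Z$ embeds in $GL_n(\mathbb C)$ for some $n$. The embedding can be chosen so that any given finite set of elements outside $F$ acts quasi-unipotently.*

Whether all free-by-cyclic groups are linear is a long-standing question; see [DS, Bu]. Linearity was known in two situations:

- for virtually special groups, including the hyperbolic ones [HW, Ag] and some polynomially growing ones [WY2];
- for virtually tubular groups, including Gersten's group [W2]. Their monodromy grows at most linearly [BC].

Theorem 2 covers every polynomially growing monodromy, of every degree. It fails in positive characteristic [Bu]. I do not treat exponentially growing monodromy, so the non-hyperbolic exponential case is left open.

**Method and credit.** Our method is related to Derbez's construction of finite covers of Haken manifolds [De, §6]. He deforms representations of the pieces to prescribe their boundary holonomy, and lets the neighbouring pieces absorb the boundary values. He removes the remaining obstruction by repeating it in a cyclic cover until it cancels. Like him, we glue representations with prescribed boundary holonomy, with algebraic groups in place of finite groups; Lemma 7 resembles his cancellation step.

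We also use Tits's reflection construction and Shalen's leading-coefficient method [Sh] (see also [DT]). The Heisenberg handles of §3 appear in [W1], and characters killing one slope, as in §7, appear in [W2]. The main new ingredients are Lemmas 3, 7 and 10.

## 2. Conventions

Representations are finite-dimensional, and complex unless stated otherwise. Groups act on trees without inversions, and edges are oriented invariantly. Subscripts denote stabilizers.

A *matrix coefficient* of $H$ is a function $f(h)=\varphi(\sigma(h)p)$, where $\sigma:H\to GL(V)$, $p\in V$ and $\varphi\in V^*$. If $f$ is bi-invariant under a subgroup $C$, we may assume that $C$ fixes $p$ and $\varphi$. Indeed, replace $V$ by the span of the right translates of $f$, which is a subquotient of $V$.

**Bending.** Let $H$ act on a tree. Suppose that matrices $z_e\in GL(V)$, indexed by the edges, satisfy $z_{he}=\sigma(h)z_e\sigma(h)^{-1}$. If the geodesic $[x,y]$ crosses $e_1,\dots,e_n$ with signs $\varepsilon_1,\dots,\varepsilon_n$, put
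$$R(x,y)=z_{e_1}^{\varepsilon_1}\cdots z_{e_n}^{\varepsilon_n}.$$
For a base vertex $o$, the formula $\sigma^z(h)=R(o,ho)\sigma(h)$ defines a representation, called a *bending* of $\sigma$. Changing $o$ conjugates it. Hence $\sigma^z$ and $\sigma$ are isomorphic on every vertex stabilizer.

## 3. Proof of Theorem 1

**Lemma 3.** *Let $G$ act on a tree whose quotient graph is finite and has no loops. Suppose that for every edge $e$ and endpoint $v$ there is an integer-valued, $G_e$-bi-invariant matrix coefficient $f_{e,v}$ of $G$ whose zero set meets $G_v$ exactly in $G_e$. Then for every vertex $o$ there is a representation $G\to GL_n(\mathbb Z)$ with kernel contained in $G_o$.*

*Proof.* Let $X$ consist of the edges and one extra $G$-fixed point $*$. For a representative $e$ of each edge orbit, with endpoints $v,w$, put
$$K(ge,he)=f_{e,v}(g^{-1}h)^2+f_{e,w}(g^{-1}h)^2 .$$
Put $K=1$ on pairs from different orbits. Then $K$ is invariant, its values are nonnegative integers, and $K(e,e)=0$.

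As there are no loops, adjacent edges in one orbit differ by an element fixing their common vertex. So $K\ge1$ on distinct adjacent edges.

Define linear forms on $\mathbb ZX$ by $\eta(y)=1$ and $\lambda_e(y)=2-6K(e,y)$ for $y\in X$. These forms span a finite-dimensional space. The quotient $\Lambda$ of $\mathbb ZX$ by their common kernel is therefore free abelian of finite rank.

Both $G$ and the involutions $r_e(x)=x-\lambda_e(x)e$ act on $\Lambda$, and $gr_eg^{-1}=r_{ge}$. Let $\rho$ be the bending by the $r_e$.

If $go\ne o$, then $\rho(g)*=r_{e_n}\cdots r_{e_1}*$, where $e_1,\dots,e_n$ are the edges of $[go,o]$. Put $e_0=*$ and $a_0=1$. Then $\rho(g)*=\sum_{j=0}^n a_je_j$, where
$$a_j=\sum_{i<j}\bigl(6K(e_j,e_i)-2\bigr)a_i .$$
We claim that $a_j\ge 2a_{j-1}$. Inductively the earlier $a_i$ are positive with sum at most $2a_{j-1}$, so $a_j\ge6a_{j-1}-4a_{j-1}$. Thus $\eta(\rho(g)*)>1=\eta(*)$, and $\rho(g)\ne1$. ∎

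**Reduction to graph manifolds.** Linearity over $\mathbb Z$ passes to subgroups and finite-index overgroups, and $GL_n(\mathbb Z)$ embeds in $SL_{n+1}(\mathbb Z)$.

It also passes to free products. Let $\pi:G_1*G_2\to G_1\times G_2\le GL_n(\mathbb Z)$ be the natural map. Apply Lemma 3 with the sum of the squared entries of $\pi(g)-1$. Then $\rho\oplus\pi$ is faithful.

By Scott's core theorem, doubling, the orientation cover and prime decomposition, we may assume that the manifold $M$ is closed, orientable and prime. By geometrization and the known cases listed in §1, we may assume that it is a non-geometric graph manifold.

By [KL, Lemma 2.1], after passing to a finite cover:

- every piece is $\Sigma_v\times S^1$, with $\Sigma_v$ orientable of genus at least $2$;
- the fibres $h_v,h_w$ of adjacent pieces form a basis of the torus group between them.

Take the double cover that is nontrivial on one handle of each piece and trivial on all the tori. Now each $\Sigma_v$ has an even number of boundary components. By [W1, Lemma 2], there is then a faithful $j_v:\pi_1\Sigma_v\to SL_2(\mathbb Z)$ sending all boundary loops to unipotents. Finally, pass to a cover induced from the dual graph, so that this graph has girth at least $6$. Put $G=\pi_1M$.

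**A representation for each piece.** Fix $v$. We construct $\sigma_v:G\to SL_3(\mathbb Z)$ on $\mathbb Z^2\oplus\mathbb Ze_3$. On the piece $v$, use $j_v\oplus1$ and kill $h_v$.

For a neighbour $w$, the fibre $h_w$ maps to some $U_w=1+p\otimes\varphi\neq1$, with $p\in\mathbb Z^2$, $\varphi\in(\mathbb Z^2)^*$ and $\varphi(p)=0$. The matrices $1+p\otimes e_3^*$ and $1+e_3\otimes\varphi$ generate a Heisenberg group $\mathcal H_w$. In this group $U_w$ is central, and each of its powers is a commutator.

Consequently, any assignment of powers of $U_w$ to the fibre and boundary loops of a piece extends to a homomorphism from its group to $\mathcal H_w$: one handle absorbs the surface relation. Apply this to $w$ and its neighbours other than $v$. On their boundary tori, send $h_w$ to $U_w$ and every other fibre to $1$.

Do this for every $w$, and send all remaining pieces to $1$. The ball of radius $2$ about $v$ is a tree, and all edge groups outside it map trivially. Extending this ball to a maximal tree and killing the stable letters gives $\sigma_v$.

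Let $e$ be the torus between $v$ and $w$. The function $f(g)=\varphi(\sigma_v(g)p)$ is $G_e$-bi-invariant and vanishes at $1$. Suppose $g\in G_v$ and $f(g)=0$. Then $\sigma_v(g)$ preserves the line through $p$, so $U_w$ commutes with its conjugate by $\sigma_v(g)$. Since $j_v$ is faithful and boundary subgroups are maximal cyclic in the free group $\pi_1\Sigma_v$, we get $g\in G_e$.

Lemma 3 now gives an integral $\rho$ with kernel in $G_v$. Moreover $G_v\cap\ker\sigma_v=\langle h_v\rangle$, and $\sigma_w(h_v)$ has infinite order. So $\rho\oplus\sigma_v\oplus\sigma_w$ is faithful. This proves Theorem 1. ∎

## 4. The inductive statement for Theorem 2

Consider a finite connected graph with edges $E_1,\dots,E_n$. A self-map is *triangular* if it fixes the vertices and sends $E_i$ to $v_iE_iu_i$, where $u_i,v_i$ are closed paths, possibly trivial, in earlier edges. Every polynomially growing outer automorphism has a positive power represented by such a map [BFH].

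A *triangular group* is a finite-index subgroup $G$ of the mapping torus group of a triangular map, together with the projection $\chi:G\to\mathbb Z$. Its *depth* is the least possible number of edges.

**Lemma 4.** *Let $G$ be triangular.*

*(a) $G$ is residually torsion-free nilpotent. In particular it is residually finite and has unique roots. Its nilpotent subgroups are abelian.*

*If its depth is positive, $G$ acts on a tree $T$ with finite quotient so that:*

*(b) Vertex stabilizers are triangular of smaller depth. Edge stabilizers are infinite cyclic, and $\chi$ is injective on them. Two edge stabilizers are equal or meet trivially.*

*(c) Each finite-index subgroup of $G_v$ contains $H\cap G_v$ for some finite-index $H\lhd G$.*

*(d) Each product $G_eG_{e'}$ is closed in the profinite topology.*

*Proof.* For (a)–(c) we may take $G$ to be the whole mapping torus group $F\rtimes\mathbb Z$.

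(a) The monodromy is unipotent on $H_1(F)$, hence on all lower central factors. So the groups $G/\gamma_cF$ are torsion-free nilpotent. A nilpotent subgroup meets $F$ in a cyclic group. It thus has Hirsch length at most $2$, and being torsion-free it is abelian.

(b) Cut the mapping torus along the annulus over the last edge. This gives the splitting, and each edge stabilizer has a generator with $\chi=1$. If two such generators satisfy $t^a=t'^b$ with $a\neq0$, then $a=b$, and so $t=t'$.

(c) Let $A\le G_v$ have finite index. By M. Hall's theorem there is a characteristic finite-index $F_0\le F$ with $F_0\cap G_v\le A$. Choose $t\in A$ with $\chi(t)\ne0$ that is central modulo $F_0$. Take $H=F_0\langle t\rangle$.

(d) See also [DHKT]. Let $t,t'$ generate the two stabilizers, and let $Q_c$ be the image of $G$ modulo $\gamma_cF$. In a finitely generated nilpotent group, a product of two subgroups is profinitely closed [LW]. So an element $g$ of the closure equals $t^at'^b$ in each $Q_c$.

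If $G_e=G_{e'}$, take $b=0$; then $\chi(g)$ determines $a$. Otherwise $t^{\chi(t')}\ne t'^{\chi(t)}$ in $Q_c$ for large $c$. By unique roots the two cyclic groups then meet trivially in $Q_c$, so $(a,b)$ is unique. In both cases $(a,b)$ is eventually independent of $c$, and $g=t^at'^b$ in $G$. ∎

Two elements are *equivalent* in $G$ if they have conjugate nonzero powers. A *marking* $S$ is a union of finitely many equivalence classes of elements with $\chi\ne0$. It restricts to a marking of each finite-index subgroup.

A representation $\rho$ of $H\le G$ is *admissible* if all elements of $S\cap H$ act quasi-unipotently. Its matrix coefficients are *admissible functions*. Admissibility is preserved by sums, tensor products, duals, complex conjugation, subquotients and extensions. It is also preserved by restriction, finite-index induction and conjugation by $G$.

Let $J_j$ be the unipotent Jordan block of size $j$. For marked $s$, the *type* $[\rho:s]$ is the Jordan type of a unipotent nonzero power of $\rho(s)$. We write it as a formal sum of the $J_j$. It depends only on the equivalence class of $s$.

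An admissible $\rho$ has *height at most $k$* if its types involve only $J_1,\dots,J_k$. Induction preserves this bound. In height at most $2$, the *rank* at $s$ is the number of blocks $J_2$ in $[\rho:s]$. For a homomorphism $\theta:H\to\mathbb Z$, write $J_j^\theta$ for the representation $h\mapsto J_j^{\theta(h)}$.

**Theorem 5.** *Let $G$ be triangular, with a marking $S$.*

*(I) For each $s\in S$ there are a finite-index $H\le G$ and an admissible function on $H$ that is bi-invariant under $C=H\cap\langle s\rangle$ and has zero set $C$.*

*(II) Let $\nu:S\to\mathbb Z$ be constant on equivalence classes. There is an admissible representation of $G$ of height at most $2$ with rank function $a+b\nu$, for some integers $a$ and $b>0$.*

The representation underlying (I) has kernel in $C$. Adding $J_2^\chi$ and inducing gives a faithful admissible representation. So Theorem 5 implies Theorem 2.

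We induct on the depth. In depth $0$, $G$ is cyclic. Take $H=\langle s\rangle$ and the zero function in (I), and the trivial representation in (II).

From now on the depth is positive and Theorem 5 is known in smaller depth. Enlarge $S$ to contain all nontrivial elements of edge stabilizers. Then $S\cap G_v$ is a marking of $G_v$. Indeed, elements of $G_v$ that are equivalent in $G$ but not in $G_v$ have powers fixing edges at $v$.

A *marked axis* is the axis in $T$ of a hyperbolic element of $S$. It is *flat* if all its edges have the same stabilizer. A finite-index $H\lhd G$ is *clean* if every marked axis maps to $H\backslash T$ as a covering of an embedded cycle.

**Lemma 6.** *Every finite-index subgroup of $G$ contains a clean one.*

*Proof.* Modulo $G$, the marked axes contain finitely many pairs of adjacent edges. Edge stabilizers are closed by Lemma 4(d). So for a sufficiently deep finite-index $H_1\lhd G$, all marked axes immerse in $H_1\backslash T$. They cover finitely many immersed loops.

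By M. Hall's theorem this graph has a finite characteristic cover in which all elevations of those loops are embedded. Take the corresponding subgroup of $H_1$. ∎

## 5. Cancelling holonomy in a cyclic cover

For a unipotent $u\in GL(V)$, write $V=\bigoplus_jM_j\otimes\mathbb C^j$, with $u$ acting as $\bigoplus 1\otimes J_j$. Its centralizer is the semidirect product of $\prod GL(M_j)$ and a unipotent group. Replacing each $GL(M_j)$ by $SL(M_j)$ gives a connected subgroup $Z(u)$, independent of the decomposition.

If all $\dim M_j$ are even, the nonzero $M_j$ are pairwise non-isomorphic irreducible modules for $\prod SL(M_j)$. In that case $Z(u)$ spans the algebra of all matrices commuting with $u$.

**Lemma 7.** *Let $H$ be clean. Let $\sigma_0$ be a representation of $H$ that is unipotent on edge stabilizers, and admissible of height at most $k$ on vertex stabilizers. Put $\sigma=\sigma_0\oplus\sigma_0^*$, and $Z_e=Z(\sigma(t_e))$, where $t_e$ generates $H_e$.*

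*Suppose that every non-flat marked axis contains edges $e,e'$ such that $Z_e\cup Z_{e'}$ acts irreducibly. Then, on some finite-index subgroup, $\sigma$ has a bending that is admissible of height at most $k$.*

*Proof.* Only hyperbolic marked elements need attention, so assume that there are some.

*Step 1: the available holonomies.* Since $H$ is clean, there is a homomorphism $\psi:H\to H_1(H\backslash T)\to\mathbb Z$ that is nonzero on all hyperbolic marked elements. Put $H_0=\ker\psi$.

Choose hyperbolic marked $s_1,\dots,s_p\in H$ such that every hyperbolic marked element has a nonzero power $H_0$-conjugate to a power of some $s_i$. The axis $\ell_i$ of $s_i$ covers an embedded cycle on which $\psi\neq0$. So it meets each $H_0$-orbit of edges at most once.

Let $W$ be a finite union of $H_0$-orbits of edges that meets every $\ell_i$. For non-flat $\ell_i$, include the two edges of the hypothesis. After replacing the $s_i$ by powers, we may assume that:

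- $\psi(s_i)=m>0$ for all $i$;
- the sets $s_i^jW$, $j\in\mathbb Z$, which do not depend on $i$, are disjoint;
- $W\cap\ell_i$ lies in a segment $[x_i,s_ix_i]$ of $\ell_i$.

Let $Y$ be the set of $H_0$-equivariant families $y(e)\in Z_e$, $e\in W$, extended by $1$ elsewhere. It is a finite product of groups $Z_e$, hence irreducible. Define
$$d(y)=\bigl(R_y(x_i,s_ix_i)\,\sigma(s_i)\bigr)_i\in SL(V)^p,\qquad X=d(Y),\qquad d_0=d(1).$$

Given $y_0,\dots,y_{n-1}\in Y$, put
$$z_{he}=\sigma(h)\,y_{j\bmod n}(e)\,\sigma(h)^{-1}\qquad(e\in W,\ \psi(h)=jm),$$
and $z=1$ on the other edges. This family is equivariant under $H'=\psi^{-1}(nm\mathbb Z)$. In the resulting bending, $s_i^n$ is conjugate to the $i$-th coordinate of $d(y_0)\cdots d(y_{n-1})$.

It therefore suffices to find $c\in X^n$ whose coordinates are quasi-unipotent, with Jordan blocks of size at most $k$.

*Step 2: long products fill a coset.* The sets $X_n=X^nd_0^{-n}$ are constructible, irreducible and increasing, and contain $1$. Their Zariski closures stabilize at some $D$. We have
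$$X_{a+b}=X_a\cdot d_0^aX_bd_0^{-a}.$$
This gives $d_0Dd_0^{-1}\subset D$, with equality by dimension, and then $DD\subset D$. So $D$ is a connected algebraic group normalized by $d_0$. The product of two dense constructible subsets of $D$ is $D$. Hence $X^n=Dd_0^n$ for all large $n$.

*Step 3: choosing $c$.* The $i$-th projection $D_i$ of $D$ contains $Z_e$ for each $e\in W\cap\ell_i$, as one sees by varying $y$ on one orbit only.

If $\ell_i$ is not flat, $D_i$ is a connected irreducible subgroup of $SL(V)$, so it is semisimple.

If $\ell_i$ is flat, $s_i$ normalizes $H_e$ and preserves $\chi$, so it centralizes $H_e$. The multiplicity spaces of $\sigma_0$ and $\sigma_0^*$ are dual, so $\sigma(s_i)$ has determinant $1$ on each $M_j$. Thus $\sigma(s_i)\in Z_e$ and $D_i=Z_e$.

A Levi subgroup $L$ of $D$ projects onto a Levi subgroup of each $D_i$. These are all semisimple, so $L$ is semisimple. Since Levi subgroups are conjugate, some element of $Dd_0$ normalizes $L$. Since $\operatorname{Out}(L)$ is finite, a power of that element acts on $L$ by an inner automorphism. So for arbitrarily large $n$ there is $c\in Dd_0^n$ centralizing $L$.

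In the non-flat case, Schur's lemma makes $c_i$ a scalar of determinant $1$. In the flat case, $c_i\in Z_e$ centralizes $\prod SL(M_j)$ for a suitable decomposition. It therefore acts on $M_j\otimes\mathbb C^j$ as $1\otimes P_j(J_j)$, for some polynomial $P_j$. Here $j\le k$, and $P_j(1)^{\dim M_j}=1$. So $c$ is as required. ∎

## 6. Extending representations of vertex groups

Put $J_0=0$ and $\delta_j=J_{j+1}-2J_j+J_{j-1}$. If $\mu$ has height at most $2$ and rank $r$ at $s$, the Clebsch–Gordan rule gives
$$[\mu\otimes J_j^\chi:s]=(\dim\mu)J_j+r\delta_j.\tag{1}$$

**Proposition 8.** *Let $k\ge2$, and let $\nu:S\to\mathbb Z$ be constant on equivalence classes. For each $v$ in a set of representatives of the vertex orbits, let $\rho_v$ be an admissible representation of $G_v$ of height at most $k$. Then some finite-index $H'\le G$ has an admissible representation $\sigma$ of height at most $k$ such that:*

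- *$\rho_v|_{H'_v}$ is a direct summand of $\sigma|_{H'_v}$ for each such $v$;*
- *$[\sigma:s]=\tau+b\nu(s)\delta_1$ for all elliptic marked $s\in H'$, with $\tau$ and $b>0$ independent of $s$.*

*Proof. Step 1: auxiliary summands.* In each $G$-orbit of non-flat marked axes, choose an axis with adjacent edges $e,e'$ that meet at a representative vertex $v$ and satisfy $G_e\ne G_{e'}$.

Pick $t\in G_e$ and $t'\in G_{e'}$ with $\chi(t)=\chi(t')\ne0$. Choose a finite-index $A\lhd G_v$ with $tA\ne t'A$. If an element of $A$ conjugated a nonzero power of $t$ to a power of $t'$, the exponents would be equal. By unique roots it would conjugate $t$ to $t'$, which is impossible modulo $A$.

So (II) for $A$ gives a representation $\mu$ of height at most $2$ with different ranks on $A\cap G_e$ and $A\cap G_{e'}$. Add to $\rho_v$ the summands $(\operatorname{Ind}_A^{G_v}\mu)\otimes J_j^\chi$ for $1\le j<k$.

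Also add $J_1^\chi,\dots,J_k^\chi$ to every $\rho_v$. Finally, add trivial summands so that all the $\rho_v$ have the same dimension $d$.

*Step 2: matching types.* We can write uniquely
$$[\rho_v:s]=dJ_1+\sum_{j=1}^{k-1}m_{v,j}(s)\delta_j ,$$
with integer coefficients. Put $\nu_1=\nu$, and $\nu_j=0$ for $j>1$. By (II) for $G_v$, there are representations $\mu_{v,j}$ of height at most $2$ with rank functions $a+b(\nu_j-m_{v,j})$.

By taking multiples, and adding copies of $J_2^\chi$ and of the trivial representation, we make $a$, $b$ and $\dim\mu_{v,j}$ independent of $v$ and $j$. By (1),
$$\rho_v'=\rho_v^{\oplus b}\oplus\bigoplus_{j<k}\mu_{v,j}\otimes J_j^\chi$$
has types $\tau+b\nu(s)\delta_1$, with $\tau$ independent of $v$ and $s$.

*Step 3: gluing.* By Lemmas 4(c) and 6, choose a clean $H$ such that $H_v$ lies in the subgroups $A$ chosen at $v$, and the edge stabilizers of $H$ at $v$ are unipotent under $\rho_v'$.

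Give $H_{gv}$ the representation $h\mapsto\rho'_v(g^{-1}hg)$. Up to isomorphism it depends only on the vertex $gv$. By Step 2, a generator of any edge stabilizer has the same Jordan form at both ends. Conjugating along a maximal tree of $H\backslash T$, and choosing intertwiners for the stable letters, glues these representations to a representation $\sigma_0$ of $H$.

*Step 4: irreducibility.* We verify the hypothesis of Lemma 7 for the edges $e,e'$ of Step 1. The same argument applies to their $G$-translates.

Let $U$ be a subspace of $\sigma_0\oplus\sigma_0^*$ invariant under $Z_e$ and $Z_{e'}$. It is invariant under all matrices commuting with $t_e$, so it splits along every $t_e$-invariant direct sum decomposition. Moreover, its intersection with a Jordan summand of size $j$ has a dimension $w(j)$ depending only on $j$.

The same holds for $t_{e'}$. The common summands $J_j^\chi$ show that the function $w$ is the same. Put $w(0)=0$. For $j<k$, the intersection of $U$ with the common summand $\mu\otimes J_j^\chi$ has dimension
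$$(\dim\mu)\,w(j)+r\bigl(w(j+1)-2w(j)+w(j-1)\bigr),$$
where $r$ may be either of the two different ranks. So the bracket vanishes, and $w(j)=jw(1)$ for $j\le k$. As $w(1)\in\{0,1\}$, the subspace $U$ is zero or everything.

Lemma 7 now gives $\sigma$. Both conclusions hold, with $\tau$ and $b$ doubled, because bending preserves the vertex representations. ∎

## 7. Proof of (II)

**Lemma 9.** *There is a clean $H$ such that two oriented marked axes covering the same oriented cycle of $H\backslash T$ lie in the same $G$-orbit.*

*Proof.* Choose finitely many marked elements, all with the same translation length, whose oriented axes represent all the orbits. Let $s,s'$ be two of them, with axes $\ell,\ell'$. Fix an edge $e$ of $\ell$ and put $e^+=s^2e$.

Modulo $\langle s'\rangle$, there are finitely many pairs $(e_1,s'^2e_1)$ of edges of $\ell'$. Consider those of the form $(ae,be^+)$ with $a,b\in G$. By Lemmas 4(d) and 6, choose a clean $H$ such that, for all these finitely many choices,
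$$a^{-1}b\in HG_eG_{e^+}\quad\Longrightarrow\quad a^{-1}b\in G_eG_{e^+}.$$

Suppose that $\ell$ and $g\ell'$ cover the same oriented cycle. By normality of $H$, this is the general case. Then one of the pairs satisfies $gae\in He$ and $gbe^+\in He^+$, after adjusting $g$ by a power of $s'$. So $a^{-1}b\in G_eG_{e^+}$, and that pair is a $G$-translate of $(e,e^+)$.

Hence some conjugate $s''$ of $s'$ has an axis passing through $e$ and $e^+$ in the same direction as $\ell$. The element $s^{-1}s''$ fixes every edge from $e$ to $se$.

If this element is trivial, we are done. Otherwise these edges have equal stabilizers by Lemma 4(b), so $\ell$ is flat. Then $s^{-1}s''$ fixes $\ell$ pointwise, and $s''$ again has oriented axis $\ell$. ∎

With this $H$, let $\alpha:H\to\mathbb Z\oplus H_1(H\backslash T)$ consist of $\chi$ and the natural projection. The marked elements have nonzero images lying on finitely many lines. The elliptic ones lie on $\mathbb Z\oplus0$, and the hyperbolic ones do not.

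Hyperbolic marked elements $s,s'$ on the same line are equivalent in $G$. Indeed, after taking powers, $\alpha(s)=\alpha(s')$. They then have the same oriented cycle, translation length and value of $\chi$. By Lemma 9 we may conjugate $s'$ to have the oriented axis of $s$. Then $s^{-1}s'$ fixes an edge and has $\chi=0$, so it is trivial.

For each of these lines, choose an integral linear form vanishing on it and on none of the others. Let $\theta$ be its composite with $\alpha$, and consider $\operatorname{Ind}_H^GJ_2^\theta$. This gives representations of height at most $2$ with the following rank functions:

- $[G:H]\cdot\mathbf 1_{\mathrm{hyp}}$, from the elliptic line, where $\mathbf 1_{\mathrm{hyp}}$ is the indicator of the hyperbolic elements;
- $[G:H]-b_c\mathbf 1_c$ with $b_c>0$, for each hyperbolic class $c\subset S$.

Modulo constants, every rational class function supported on the hyperbolic classes is a nonnegative rational combination of these.

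Apply Proposition 8 with $k=2$ and trivial $\rho_v$, and induce to $G$. The resulting rank function has the form $a+b\nu$ on elliptic elements. Take a multiple of this representation and add the representations above to correct the hyperbolic values. This proves (II). ∎

## 8. Ping-pong that preserves admissibility

A *kernel* on an $H$-set $X$ is a function on $X\times X$. It is *admissible* if it equals $\varphi_x(p_y)$ for equivariant maps $p:X\to V$ and $\varphi:X\to V^*$, with $V$ admissible.

Admissible kernels include the constants. They are closed under sums, products, transposition and complex conjugation. On $H/C$ they correspond to $C$-bi-invariant admissible functions, by $K(gC,hC)=f(g^{-1}h)$.

**Lemma 10.** *Let $H$ be clean and let $E$ be one $H$-orbit of edges. Let $K$ be an admissible kernel on $E$ with $K(e,e)=0$. Call a geodesic* good *if $K(e,e')\ne0$ whenever $e,e'$ are successive $E$-edges on it that are crossed with opposite signs.*

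*For every vertex $o$ there is an $H_o$-bi-invariant admissible function $f$ on $H$ with $f(1)=0$, such that $f(h)\ne0$ whenever $[o,ho]$ is good and contains an $E$-edge.*

*Proof.* Call two edges *coaxial* if they lie on a common marked axis. We modify $K$ twice and then bend.

*Step 1: vanishing on coaxial pairs.* Let $\psi(h)$ be the signed number of $E$-edges in $[o,ho]$. Let $\Delta(e,e')$ be the signed number of $E$-edges between the initial vertices of $e$ and $e'$. The kernel $\Delta$ is admissible, being realized in $J_2^\psi$. It vanishes on successive $E$-edges crossed with opposite signs.

Since $H$ is clean, a marked axis crosses all its $E$-edges with the same sign. There are finitely many $H$-orbits of pairs $(\ell,e)$, where $\ell$ is a marked axis and $e\in E\cap\ell$.

For each representative pair choose a marked $s\in H$ with axis $\ell$ that acts unipotently in the representation realizing $K$. Taking powers, we may assume that $\psi(s)=m>0$ is the same for all pairs. Then $K(e,s^je)=P(jm)$ for a polynomial $P$ with $P(0)=0$. Moreover, the edges $s^je$ are exactly the $e'\in E\cap\ell$ for which $m$ divides $\Delta(e,e')$.

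Let $K_1$ be the sum of
$$\mathbf 1_{\{m\mid\Delta\}}\;|K|^2\prod_P|K-P(\Delta)|^2$$
and its transpose. The indicator comes from a finite permutation representation, so $K_1$ is admissible. It is symmetric and nonnegative, and it vanishes on the diagonal and on coaxial pairs. It is positive wherever $\Delta=0$ and $K\ne0$.

*Step 2: summing along geodesics.* If $[x,y]$ crosses the $E$-edges $e_i$ with signs $\varepsilon_i$, put
$$q(x,y)=\sum_{i,j}\varepsilon_i\varepsilon_jK_1(e_i,e_j).$$

We check that $q$ is admissible. Write $K_1(e,e')=\varphi_e(p_{e'})$, with $p_{e'}\in V$. Let $\Pi(x)$ and $\Phi(x)$ be the signed sums of the $p_e$ and $\varphi_e$ along $[o,x]$. The formula
$$h(v,\lambda)=(hv+\lambda\Pi(ho),\lambda)$$
defines an admissible representation on $V\oplus\mathbb C$, and $x\mapsto(\Pi(x),1)$ is equivariant. The same holds for $\Phi$. On the tensor product, the bilinear form
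$$\bigl((v,\lambda)\otimes(\varphi,\kappa),\ (v',\lambda')\otimes(\varphi',\kappa')\bigr)\longmapsto(\kappa\varphi'-\kappa'\varphi)(\lambda v'-\lambda'v)$$
is invariant and realizes $q$.

Now put
$$L(e,e')=\sum_{x\in\partial e,\ y\in\partial e'}q(x,y)^2.$$
This is a nonnegative admissible kernel on $E$. It vanishes on the diagonal and on coaxial pairs.

*Step 3: bending.* Changing notation, write $L(e,e')=\varphi_e(p_{e'})$ in an admissible representation $\sigma$. After adding two trivial summands, we may assume that there are $H$-fixed $p_*,\varphi_*$ with
$$\varphi_*(p_e)=\varphi_e(p_*)=1,\qquad\varphi_*(p_*)=0.$$
For $u\in\mathbb C$, bend $\sigma$ by $z_e=1+u\,p_e\otimes\varphi_e$ on $E$, and by $1$ elsewhere. Note that $z_e^{-1}=1-u\,p_e\otimes\varphi_e$.

This bending is admissible. Elliptic elements keep their eigenvalues. For a hyperbolic marked $s$ with axis $\ell$, move the base vertex to $\ell$, and let $U$ be the span of the $p_e$ with $e\in E\cap\ell$. Then $U$ is $\sigma(s)$-invariant. Since $L$ vanishes on coaxial pairs, each $z_e$ along $\ell$ acts trivially on $U$ and on the quotient by $U$. So $\sigma^z(s)$ has the same eigenvalues as $\sigma(s)$.

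*Step 4: the leading coefficient.* Put $f(h)=\varphi_*(\sigma^z(h)p_*)$, with base vertex $o$. This function is $H_o$-bi-invariant and $f(1)=0$. If $[o,ho]$ has $E$-edges $e_1,\dots,e_n$, then
$$f(h)=\sum_{r\ge1}\ \sum_{i_1<\dots<i_r}u^r\,\varepsilon_{i_1}\cdots\varepsilon_{i_r}\prod_{a<r}L(e_{i_a},e_{i_{a+1}}).\tag{2}$$

Suppose that this geodesic is good and $n\ge1$. Divide $1,\dots,n$ from left to right into intervals $I_1,\dots,I_d$, each as long as possible subject to $K_1$ vanishing on all its pairs. Then:

- The sign is constant on each interval, because the geodesic is good.
- $L$ vanishes on all pairs within one interval.
- If $i$ and $j$ are the first indices of $I_a$ and $I_{a+1}$, then $L(e_i,e_j)>0$. Indeed, at the outer endpoints of these two edges, $q=\pm2\sum_{l\in I_a}K_1(e_l,e_j)$, which is nonzero by maximality of $I_a$.

So a nonzero term of (2) uses at most one index from each interval. All nonzero terms of degree $d$ use one index from every interval, and hence have the same sign. The term using the first indices is nonzero.

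Thus (2) is a nonzero polynomial in $u$. Choose $u$ outside the roots of these countably many polynomials. ∎

## 9. Proof of (I)

We first record a consequence of Proposition 8.

**(E)** *Let $f$ be an admissible function on a finite-index subgroup $A\le G_v$, bi-invariant under $C\le A$. Then some finite-index $H'\le G$ with $H'_v\le A$ has a $(C\cap H')$-bi-invariant admissible function that agrees with $f$ on $H'_v$.*

Indeed, realize $f$ by a $C$-fixed vector and covector. Induce that representation to $G_v$ and apply Proposition 8. After shrinking $H'$ by Lemma 4(c), the original representation is a direct summand on $H_v'$. Extend the covector by zero on an invariant complement.

**Vertex stabilizers are zero sets.** Apply (I) in the vertex groups to generators of the incident edge groups, and then apply (E). There are finitely many cases modulo $G$. Choose a clean $H$ inside all the resulting subgroups, and list its edge orbits as $E_1,\dots,E_r$. Conjugating by $G$ gives the case $i=0$ of the following statement.

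> $(*_i)$ For every edge $e$ and endpoint $x$, there is an $H_e$-bi-invariant admissible function $f_{e,x}$ on $H$ with $f_{e,x}(1)=0$, such that $f_{e,x}(h)\ne0$ whenever $h\notin H_e$ and $[x,hx]$ uses only edges of $E_1\cup\dots\cup E_i$.

Assume $(*_{i-1})$. Take $e\in E_i$ with endpoints $x,y$. Let $K$ be the kernel on $E_i$ given by $|f_{e,x}|^2+|f_{e,y}|^2$.

Every geodesic in $E_1\cup\dots\cup E_i$ is good for $K$. To see this, let $ge,g'e$ be successive $E_i$-edges crossed with opposite signs. Their facing endpoints are either $gx,g'x$ or $gy,g'y$. The segment between them uses only earlier orbits, so $(*_{i-1})$ applies to $g^{-1}g'$.

For each vertex $o$, Lemma 10 now gives a function $g_{o,i}$. Replacing every $f_{e,x}$ by $|f_{e,x}|^2+|g_{x,i}|^2$ proves $(*_i)$.

Finally put $g_o=\sum_i|g_{o,i}|^2$. This function is admissible and $H_o$-bi-invariant. Its zero set is $H_o$: if $ho\ne o$, consider the largest $i$ such that $[o,ho]$ contains an edge of $E_i$.

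**Elliptic $s$.** Say $s\in G_v$. By (I) for $G_v$ and (E), some finite-index $H'$ has an $(H'\cap\langle s\rangle)$-bi-invariant admissible function $f$ whose zero set meets $H'_v$ in $H'\cap\langle s\rangle$. Then $|f|^2+g_v$, restricted to $H\cap H'$, proves (I) for $s$.

In particular, $G$ has a faithful admissible representation $\rho$.

**Hyperbolic $s$.** Let $\ell$ be its axis. Choose $m>0$ with $\rho(s^m)$ unipotent, and put $N=\log\rho(s^m)$. Choose a clean $H$ with $\chi(H)\subset\chi(s)\mathbb Z$, and let $s^j$ generate $C=H\cap\langle s\rangle$.

Let $\psi:H\to\mathbb Z$ count signed crossings of one edge of the cycle covered by $\ell$. Consider the functions
$$\theta=\psi(s^j)\chi-\chi(s^j)\psi,\qquad f_w(h)=\operatorname{tr}\,w\bigl(N,\rho(h)N\rho(h)^{-1}\bigr),$$
where $w$ runs over the nonempty positive words in two letters of length at most $(\dim\rho)^2$. These functions are admissible and $C$-bi-invariant, and they vanish at $1$.

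Suppose that they all vanish at $h\in H$. The words span the non-unital algebra generated by $N$ and $\rho(h)N\rho(h)^{-1}$. The trace vanishes on this algebra, so the algebra is nilpotent. Hence $s^m$ and $hs^mh^{-1}$ generate a nilpotent group, and they commute by Lemma 4(a).

Therefore $h$ preserves $\ell$. Since $H$ is clean, $h$ translates $\ell$ by an amount proportional to $\psi(h)$. Write $\chi(h)=i\chi(s)$ with $i\in\mathbb Z$. The equation $\theta(h)=0$ says that $h$ and $s^i$ translate $\ell$ by the same amount. So $hs^{-i}$ fixes an edge and has $\chi=0$. Thus $h=s^i\in C$.

Hence $|\theta|^2+\sum_w|f_w|^2$ has zero set $C$. This proves (I), completes the induction, and proves Theorems 5 and 2. ∎
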